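\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}

\newtheorem{ut}{Theorem}
\newtheorem{ul}{Lemma}
\newtheorem{ucl}{Claim}
\newtheorem{uq}{Question}
\theoremstyle{definition}
\newtheorem{ue}{Example}

\begin{document}

\title{Rational curves and $\sigma$-finite Hausdorff measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A continuum has $\sigma$-finite length in some metric if and only if every two of its points are separated by uncountably many pairwise disjoint countable closed sets. This solves a problem of Eilenberg and Harrold. We also characterize, for every $n$, the compacta which admit a metric of $\sigma$-finite Hausdorff $n$-measure. The direct generalization of the one-dimensional criterion is correct precisely when $n\neq 2$. As an application, no biconnected or indecomposable connected set embeds into a curve of $\sigma$-finite length.
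\end{abstract}

\maketitle

\section{Introduction}

In \textit{La dimension et la mesure} \cite{szp}, from 1937, E. Szpilrajn proved that a separable metrizable space has dimension less than $n$ exactly when its Hausdorff measure $\HH^n$ vanishes for some compatible metric. The finer study of length was taken up by S. Eilenberg and O.G. Harrold in 1943 \cite{eh}. In present terminology, they showed that a continuum can be metrized with finite length if and only if it is \textit{totally regular}: for every countable set $E$ it has a basis of open sets whose boundaries are finite and miss $E$. See also \cite{bnt,fre}.

A companion problem goes back to the same authors (see \cite{mau,st}): \textit{Which continua have $\sigma$-finite length in some compatible metric?} R.D. Mauldin \cite{mau} proved that a compactum has this property if it is a finite union of closed sets which have it. I. Stasyuk and E.D. Tymchatyn \cite{st} proved that a separable metric space which is a countable union of closed sets, each admitting finite length, embeds into $\R^3$ with $\sigma$-finite length. To our knowledge no characterization has been found.

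A continuum of $\sigma$-finite length is \textit{rational}; it has a basis with countable boundaries. But rational curves can be far from any intuitive notion of a curve with length. Answering a question of J. Grispolakis \cite[Problem 79]{hpb}, D.S. Lipham \cite{lip} showed that they can contain biconnected sets with dispersion points, and also indecomposable connected sets.

Here we solve the Eilenberg--Harrold problem. Call a compactum \textit{totally rational} if for every countable set $E$ it has a basis of open sets whose boundaries are countable and miss $E$. We prove: \textit{A compactum has $\sigma$-finite length in some metric if and only if it is totally rational.} It follows that Lipham's phenomena never occur in curves of $\sigma$-finite length, and that Mauldin's sum theorem holds for countable unions.

In fact, Theorem 1 settles the problem in every dimension. \textit{For $n\neq 2$, a compactum $X$ has $\sigma$-finite $\HH^n$ in some metric if and only if, for every countable $E\subseteq X$, there is a countable $Q\subseteq X\setminus E$ with $\dim (X\setminus Q)<n$.} An example shows that this is false for $n=2$. In that dimension the correct condition is that disjoint closed sets can be separated by totally rational compacta. In all dimensions, the metric can be taken from an embedding into $\R^{2n+1}$ with countably $n$-rectifiable image.

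The necessity of these conditions is a routine consequence of Eilenberg's coarea inequality. For sufficiency, the main difficulty is that the hypothesis supplies only $\aleph_1$ unrelated countable sets, whereas a measure needs a Cantor set of them, arranged as fibers of one map. The perfect set theorem does not apply, since the countable compact sets form a coanalytic, non-Borel family. We obtain the Cantor set by isolating one obstructing point and repeatedly splitting it in two (Claim 3). No axioms beyond ZFC are used.

\section{Preliminaries}

\subsection{Terminology}

All spaces are separable and metrizable, all maps are continuous, and finite sets count as countable. A \textit{compactum} is a compact space, and a \textit{continuum} is a non-degenerate connected compactum. A closed set $L\subseteq X$ is a \textit{partition} between $A$ and $B$ if $X\setminus L$ is the union of two disjoint open sets containing $A$ and $B$, respectively.

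A map $g$ on a compactum is \textit{light} if its fibers contain no continua. It is \textit{countable over} a set $K$ if $g^{-1}(y)$ is countable for every $y\in K$. A subset of a Euclidean space is \textit{countably $n$-rectifiable} if it is covered, up to an $\HH^n$-null set, by countably many Lipschitz images of subsets of $\R^n$. We identify $\R$ with the first coordinate axis of $\R^n$.

A non-degenerate connected space is \textit{biconnected} if it has no decomposition into two disjoint non-degenerate connected sets. It is \textit{indecomposable} if all of its proper closed connected subsets are nowhere dense.

\subsection{Classical theorems}

Besides the countable closed sum theorem and the addition theorem for dimension, we use the following.

\begin{itemize}
\item[(T1)] \cite{eng} If $M\subseteq X$ and $\dim M\leq m$, where $m\geq0$, then between disjoint closed subsets of $X$ there is a partition $L$ with $\dim (L\cap M)\leq m-1$. If $\dim X\leq m$, then every map from a closed subset of $X$ to the $m$-sphere extends over $X$. A closed map with zero-dimensional fibers does not lower dimension.
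\item[(T2)] (Hurewicz \cite{hur}) If $X$ is a compactum and $\dim X\leq n$, then the light maps form a dense $G_\delta$ in $C(X,\R^n)$.
\item[(T3)] (Borsuk; see \cite{kur}) Of two homotopic maps from a closed subset of $X$ to an open set $U\subseteq\R^n$, if one extends to a map $X\to U$ then so does the other.
\item[(T4)] (Eilenberg's inequality \cite[2.10.25]{fed}) If $\HH^n$ is $\sigma$-finite on a metric space $X$, $m\leq n$, and $g:X\to\R^m$ is Lipschitz, then $\HH^{n-m}$ is $\sigma$-finite on almost every fiber of $g$. For $m=n$, almost every fiber is countable.
\item[(T5)] (Oxtoby--Ulam \cite{ou}) A non-atomic Borel probability measure on $[0,1]^n$ which is positive on non-empty open sets and vanishes on the boundary is carried to Lebesgue measure by a homeomorphism of $[0,1]^n$.
\item[(T6)] (Lusin--Novikov \cite[18.10 and 15.2]{kec}) The domain of a countable-to-one Borel function between standard Borel spaces is a countable union of Borel sets, each mapped Borel isomorphically onto a Borel set.
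\end{itemize}

By (T1), a compactum $X$ is totally rational if and only if for each countable $E$ there is a countable $Q\subseteq X\setminus E$ with $\dim(X\setminus Q)\leq 0$. By compactness it is also equivalent that between any two points there is a countable partition missing $E$. For a continuum, transfinite recursion turns this into the condition in the abstract.

\subsection{Extension problems}

Fix a compactum $X$ and $n\geq 1$. A \textit{problem} is a pair $(V,f)$, where $V\subseteq X$ is open and $f:\partial V\to\R^n\setminus\{0\}$ is a map. A \textit{solution} is an extension $g:\overline V\to\R^n$ of $f$. Its zero set $Z(g)$ is a compact subset of $V$. If $g$ is defined on a set containing $\partial W$, we write $(W,g)$ for $(W,g|\partial W)$.

A problem is \textit{tame} if it has a solution which is countable over some Cantor set $K$ with $0\in K\subseteq\R$. Note that $K$ may be taken inside any neighborhood of $0$.

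\begin{ul}Let $(V,f)$ be a problem.
\begin{itemize}
\item[(i)] If $g$ solves $(V,f)$, and $f'$ is homotopic to $f$ in $\R^n\setminus\{0\}$, then $(V,f')$ has a solution with zero set $Z(g)$ which equals $g$ near $Z(g)$. In particular, tameness depends only on the homotopy class of $f$.
\item[(ii)] Suppose $(V,f)$ is tame. Let $B\subseteq B^*$ be an open and a closed ball centered at $0$ with $f(\partial V)\subseteq B^*\setminus B$, and let $K\subseteq B\cap \R$ be a Cantor set. Then $(V,f)$ has a solution with values in $B^*$ which is countable over $K$.
\item[(iii)] Suppose $g$ solves $(V,f)$, and $Z(g)$ is covered by finitely many open sets $V_i\subseteq V$ with disjoint closures. If every $(V_i,g)$ is tame, then so is $(V,f)$.
\end{itemize}
\end{ul}

\begin{proof}
(i) Take an open $N\supseteq Z(g)$ with $\overline N\subseteq V$. Apply (T3) in $\overline V\setminus N$ to the given homotopy on $\partial V$ and the stationary one on $\partial N$. By compactness, the old and new solutions have the same fibers over all points near $0$.

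(ii) Let $g$ be a solution which is countable over a Cantor set $K_0\subseteq B\cap\R$. Some increasing homeomorphism $\theta_1$ of $\R$, with compact support in $B\cap \R$, takes $K_0$ onto $K$. Put
$$\theta(s,z)=\big(s+\lambda(z)(\theta_1(s)-s),z\big),$$
where $\lambda:\R^{n-1}\to[0,1]$ has small support and $\lambda(0)=1$. This is a homeomorphism of $\R^n$ supported in $B$. Follow $\theta g$ by the radial retraction onto $B^*$.

(iii) Take an open ball $B$ about $0$ missing $g(\overline V\setminus\bigcup V_i)$ and a Cantor set $K$ with $0\in K\subseteq B\cap \R$. Redefine $g$ on each $V_i$ using (ii).
\end{proof}

Let $g$ be a solution of $(V,f)$ with countable zero set. Call $x\in Z(g)$ \textit{regular} if it has a neighborhood $O\subseteq V$ such that $(W,g)$ is tame for every open $W\subseteq O$ with $\partial W\cap Z(g)=\varnothing$. Otherwise call $x$ \textit{singular}. This depends only on the germ of $g$ at $x$, and the singular zeros form a closed set.

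\begin{ul}Let $g$ be a solution of $(V,f)$ with countable zero set.
\begin{itemize}
\item[(i)] If $g$ has no singular zero, then $(V,f)$ is tame.
\item[(ii)] Let $x$ be an isolated point of the set of singular zeros. For every sufficiently small open $W\ni x$ with $\partial W\cap Z(g)=\varnothing$, the problem $(W,g)$ is not tame.
\end{itemize}
\end{ul}

\begin{proof}
(i) The zero-dimensional compactum $Z(g)$ is covered by finitely many open sets with disjoint closures, each inside one of the neighborhoods $O$. Apply Lemma 1(iii).

(ii) In a neighborhood of $x$ containing no other singular zero, there is an open $W_0$ such that $\partial W_0\cap Z(g)=\varnothing$ and $(W_0,g)$ is not tame. By (i), $x\in W_0$. Let $W$ be as in the statement, with $\overline W\subseteq W_0$. The compact set $(Z(g)\cap W_0)\setminus W$ has an open neighborhood $W'\subseteq W_0$ whose closure misses $\overline W$. By (i), $(W',g)$ is tame. By Lemma 1(iii), $(W,g)$ cannot be tame as well.
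\end{proof}

Partitions produce solutions in the following standard way. Given $(V,f)$, extend $f$ to $h=(h^1,\dots,h^n):X\to\R^n$, and choose $\delta>0$ with $\max_i|h^i|>\delta$ on $\partial V$. Suppose that $g=(g^1,\dots,g^n):X\to \R^n$ satisfies, for each $i$,
\begin{equation}\label{sign}
g^i\text{ has the same sign as }h^i\text{ wherever }|h^i|\geq\delta.
\end{equation}
Then $g|\partial V$ is linearly homotopic to $f$ in $\R^n\setminus\{0\}$. If $L$ is a partition between $\{h^i\leq-\delta\}$ and $\{h^i\geq\delta\}$, then the signed distance to $L$ (read as $\pm1$ if $L=\varnothing$) satisfies \eqref{sign} and has zero set $L$.

\begin{ul}If $\dim(X\setminus Q)<n$, then every problem has a solution with zero set in $Q$.\end{ul}

\begin{proof}
Applying (T1) $n$ times, choose such partitions $L_1,\dots,L_n$ with $L_1\cap\dots\cap L_n\subseteq Q$. Use their signed distances and Lemma 1(i).
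\end{proof}

The next lemma turns two solutions into two fibers of a single solution. It is the only source of the restriction $n\neq2$.

\begin{ul}Assume $n\neq 2$ and $\dim X\leq n$. Let $B$ be an open ball centered at $0$, let $c_0<c_1$ lie in $B\cap\R$, and let $(V,f)$ be a problem with $f(\partial V)\cap B=\varnothing$. Suppose $g_0$ and $g_1$ are solutions with disjoint countable zero sets. Then there is a solution $H$ such that
$$H^{-1}\{c_0,c_1\}=Z(g_0)\cup Z(g_1),$$
and near each point of $Z(g_i)$ we have $H=c_j+g_i$ for some $j\in\{0,1\}$.
\end{ul}

\begin{proof}
\underline{Case 1:} $n=1$. Put $u=\max(g_0,g_1)$ and $v=\min(g_0,g_1)$. The sets $Z(u)$ and $Z(v)$ are disjoint, with union $Z(g_0)\cup Z(g_1)$. Near a point of $Z(g_i)$, whichever of $u,v$ vanishes at that point coincides with $g_i$. Define $J(x)$ to be
$$(-\infty,c_0),\quad\{c_0\},\quad(c_0,c_1),\quad\{c_1\},\quad\text{or}\quad(c_1,\infty),$$
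according as $u<0$, $u=0$, $v<0<u$, $v=0$, or $v>0$ at $x$. There are local continuous selections of $J$: the map $c_0+u$ near $Z(u)$, the map $c_1+v$ near $Z(v)$, the map $g_0$ near $\partial V$, and constants near all other points. Patch them by a partition of unity, leaving the first three unchanged near $Z(u)$, $Z(v)$ and $\partial V$. Since each $J(x)$ is convex, the result is a selection $H$, as required.

\underline{Case 2:} $n\geq3$. Choose open sets $N_i\supseteq Z(g_i)$ with disjoint closures in $V$, such that on $\overline{N_i}$ we have $|g_i|<|c_0-c_1|$ and $g_{1-i}$ is null-homotopic in $\R^n\setminus\{0\}$. This is possible because $N_i$ may be taken to be a finite union of small sets with disjoint closures. Put
$$F=\overline V\setminus(N_0\cup N_1),\qquad A=\partial V\cup\partial N_0\cup\partial N_1,\qquad U=\R^n\setminus\{c_0,c_1\}.$$
Define $\varphi:A\to U$ to be $f$ on $\partial V$ and $c_i+g_i$ on $\partial N_i$. It suffices to extend $\varphi$ to a map $F\to U$, and then use $c_i+g_i$ on $N_i$.

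As maps $A\to\R^n\setminus\{c_i\}$, $\varphi$ and $c_i+g_i$ are homotopic. Indeed, on $\partial V$ they are joined by $f+tc_i$, on $\partial N_i$ they agree, and on $\partial N_{1-i}$ both are null-homotopic. By (T3), $\varphi$ extends to a map $F\to\R^n\setminus\{c_i\}$ for each $i$.

Let $\Sigma_i$ be the sphere of radius $\frac12|c_0-c_1|$ about $c_i$. The wedge $\Sigma=\Sigma_0\cup\Sigma_1$ is a deformation retract of $U$, so $\varphi$ is homotopic in $U$ to a map $\psi:A\to\Sigma$. Regard $\Sigma$ as a subset of $\Sigma_0\times\Sigma_1$ in the usual way. The coordinate projection $\Sigma\to\Sigma_i$ is homotopic in $\R^n\setminus\{c_i\}$ to the inclusion. Hence the $i$-th coordinate of $\psi$ extends to a map of $F$ into $\R^n\setminus\{c_i\}$, and so into $\Sigma_i$. Thus $\psi$ extends to $\Psi:F\to\Sigma_0\times\Sigma_1$.

The product is obtained from $\Sigma$ by attaching one cell of dimension $2n-2$. Let $P$ be a round closed ball in that open cell. Since $\dim F\leq n\leq 2n-3$, by (T1) we can redefine $\Psi$ on $\Psi^{-1}(P)$ to take values in $\partial P$, without changing it on $\Psi^{-1}(\partial P)$. The complement of the interior of $P$ retracts onto $\Sigma$. So $\psi$ extends to a map $F\to\Sigma$, and (T3) gives the desired extension of $\varphi$.
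\end{proof}

\subsection{Light maps}

\begin{ul}Let $X$ be a compactum with $\dim X\leq n$.
\begin{itemize}
\item[(i)] If every problem is tame, then there is a light map $g:X\to\R^n$ such that every ball contains a Cantor set over which $g$ is countable.
\item[(ii)] If $Q$ is countable and every problem has a solution with zero set in $Q$, then there is a light map $g:X\to\R^n$ such that every ball contains a point whose fiber lies in $Q$.
\end{itemize}
\end{ul}

\begin{proof}
Enumerate the rational open balls as $B_1,B_2,\dots$. Starting from any map $g_0$, we construct light maps $g_k$ and sets $K_k\subseteq B_k$. These are Cantor sets in case (i) and singletons in case (ii). The fibers of $g_k$ over $K_k$ will be as required, and will not change at later steps.

Given $g_{k-1}$, take a small open ball $B\subseteq B_k$ whose closure misses $K_1\cup\dots\cup K_{k-1}$. Let $V=g_{k-1}^{-1}(B)$, so that $g_{k-1}(\partial V)\subseteq\partial B$. Treating the center of $B$ as the origin, redefine $g_{k-1}$ on $V$, with values in $\overline B$, to get a map $g'$ with the required fibers over some $K_k\subseteq B$. In case (i) this is Lemma 1(ii). In case (ii) use the hypothesis and the radial retraction onto $\overline B$.

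Put $K=K_1\cup\dots\cup K_k$ and $g_k=g'+\dist(g',K)\,\eta$, where $\eta\in C(X,\R^n)$ and $\|\eta\|<1$. Then $g_k$ and $g'$ have the same fibers over $K$. For each compact $C\subseteq X\setminus (g')^{-1}(K)$, the assignment $\eta\mapsto g_k|C$ is continuous and open. By (T2) and the Baire Category Theorem, there are arbitrarily small $\eta$ for which $g_k$ is light on each of countably many such sets $C$ covering $X\setminus (g')^{-1}(K)$. By the sum theorem, $g_k$ is then light. Note that $g_k$ can be made as close to $g_{k-1}$ as we wish.

Let $\mathcal U_k$ be the set of maps $g$ such that all components of fibers of $g$ have diameter less than $1/k$, and $g^{-1}(K_j)$ lies in the open $1/k$-neighborhood of $g_j^{-1}(K_j)$ for each $j\leq k$. It is an open set containing $g_k$. If the successive changes are small enough, then $(g_k)$ converges to a map $g\in\bigcap_k\mathcal U_k$. This map is light, and has the same fibers over $K_j$ as $g_j$.
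\end{proof}

For a light map $g:X\to\R^n$, a \textit{sheet} is a pair $(B,C)$, where $B$ is a rational open ball of radius at most $1$ and $C$ is a clopen subset of $g^{-1}(\overline B)$. There are countably many sheets. By compactness, every clopen subset of a fiber $g^{-1}(y)$ equals $C\cap g^{-1}(y)$ for some sheet with $y\in B$.

\section{Main theorem}

\begin{ut}Let $X$ be a compactum and $n\geq1$. The following are equivalent.
\begin{itemize}
\item[(a)] $X$ has a compatible metric for which $\HH^n$ is $\sigma$-finite.
\item[(b)] $X$ is homeomorphic to a countably $n$-rectifiable subset of $\R^{2n+1}$.
\item[(c)] There is a light map $X\to\R^n$ almost all of whose fibers are countable.
\end{itemize}
If $n\neq2$, they are also equivalent to:
\begin{itemize}
\item[(d)] For every countable $E\subseteq X$ there is a countable $Q\subseteq X\setminus E$ with $\dim(X\setminus Q)<n$.
\end{itemize}
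If $n\geq2$, then \textnormal{(a)--(c)} are equivalent to:
\begin{itemize}
\item[(e)] Between any two disjoint closed subsets of $X$ there is a partition which has a compatible metric of $\sigma$-finite $\HH^{n-1}$.
\end{itemize}
\end{ut}

For $n=1$, condition (d) says that $X$ is totally rational. So for $n=2$, condition (e) asks for totally rational partitions. Thus the characterization is purely topological in every dimension.

Clearly (b) implies (a). The rest of the proof consists of five claims.

\begin{ucl}\textnormal{(a)} implies \textnormal{(d)} for all $n\geq 1$, and implies \textnormal{(e)} for $n\geq2$.\end{ucl}

\begin{proof}[Proof of Claim 1]
Let $A$ and $B$ be disjoint non-empty closed sets, and let $E$ be countable. By (T4), for almost every $t\in(0,\dist(A,B))$ the partition $\{x:\dist(x,A)=t\}$ has $\sigma$-finite $\HH^{n-1}$ and misses $E$. This gives (e).

It also gives a countable basis whose boundaries $L_k$ have $\sigma$-finite $\HH^{n-1}$ and miss $E$. There are countable $Q_k\subseteq L_k$ with $\dim(L_k\setminus Q_k)<n-1$. For $n=1$ take $Q_k=L_k$, and for $n>1$ use induction. Then $Q=\bigcup_k Q_k$ is as in (d).
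\end{proof}

By the addition theorem, (d) implies $\dim X\leq n$. In view of Claim 1, so does (e).

\begin{ucl}If $n\geq2$ and \textnormal{(e)} holds, then every problem is tame.\end{ucl}

\begin{proof}[Proof of Claim 2]
Given $(V,f)$, take $h$ and $\delta$ as in \eqref{sign}. Let $L$ be a partition between $\{h^n\leq-\delta\}$ and $\{h^n\geq\delta\}$, with a metric of $\sigma$-finite $\HH^{n-1}$. Approximate $h'=(h^1,\dots,h^{n-1})$ on $L$ within $\delta/2$ by a map $\varphi:L\to\R^{n-1}$ which is Lipschitz for that metric. By (T4) and Fubini's theorem, $\varphi$ is countable over a Cantor set which lies within $\delta/2$ of $0$ on a line parallel to $\R$. After a translation, $|\varphi-h'|<\delta$ on $L$ and $\varphi$ is countable over a Cantor set $K$ with $0\in K\subseteq\R$.

Extend $\varphi$ over $X$, keeping $|\varphi-h'|<\delta$. Let $g^n$ be the signed distance to $L$ in $X$. Then $(\varphi,g^n)$ satisfies \eqref{sign} and is countable over $K$. By Lemma 1(i), $(V,f)$ is tame.
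\end{proof}

\begin{ucl}If $n\neq2$ and \textnormal{(d)} holds, then every problem is tame.\end{ucl}

\begin{proof}[Proof of Claim 3]
Call a problem \textit{critical} if it is not tame and, for every countable $E\subseteq X$, it has a solution whose zero set is countable, misses $E$, and contains exactly one singular zero. We show that a problem which is not tame gives rise to a critical one, and then that critical problems do not exist.

\underline{Step 1:} \textit{A countable exceptional set.} Fix a countable basis $\mathcal B$ of $X$ which is closed under finite unions. For $W\in\mathcal B$ there are only countably many homotopy classes of maps $\partial W\to\R^n\setminus\{0\}$. By Lemma 1(i), criticality depends only on the class, and a set $E$ which witnesses its failure does so for the whole class. Choose a witness for each $W\in\mathcal B$ and each class which is neither tame nor critical. Let $E_0$ be the union of these countably many countable sets. We have:

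\begin{itemize}
\item[($*$)] Let $g$ be a solution of any problem, with countable zero set missing $E_0$, and let $x$ be isolated among its singular zeros. Then $(W,g)$ is a critical problem for arbitrarily small open sets $W\ni x$.
\end{itemize}

Indeed, since $Z(g)$ is compact and zero-dimensional, there are arbitrarily small $W\in\mathcal B$ containing $x$ with $\partial W\cap Z(g)=\varnothing$. When $W$ is small, $(W,g)$ is not tame by Lemma 2(ii), and its solution $g|\overline W$ has exactly one singular zero. The zeros of this solution miss $E_0$, so $(W,g)$ is critical.

Suppose some problem is not tame. By (d) and Lemma 3, it has a solution with countable zero set missing $E_0$. By Lemma 2(i), the singular zeros form a non-empty countable compactum, which has an isolated point. By ($*$), a critical problem exists.

\underline{Step 2:} \textit{Splitting a critical problem.} For $\sigma\in2^{<\omega}$ define $c_\sigma\in\R$ by
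$$c_\varnothing=0,\qquad c_{\sigma0}=c_\sigma,\qquad c_{\sigma1}=c_\sigma+\tfrac12\cdot10^{-|\sigma|}.$$
Let $B_\sigma\subseteq\R^n$ be the open ball of radius $10^{-|\sigma|}$ about $c_\sigma$, and let $B^*_\sigma$ be the concentric closed ball of twice that radius. Then $B^*_{\sigma0}$ and $B^*_{\sigma1}$ are disjoint subsets of $B_\sigma$. The set $K=\bigcap_k\bigcup_{|\sigma|=k}B^*_\sigma$ is a Cantor set with $0\in K\subseteq \R$, and $K\cap B^*_\sigma\subseteq B_{\sigma0}\cup B_{\sigma1}$.

Say that $(V,f)$ has \textit{type $\sigma$} if $f(\partial V)\subseteq B^*_\sigma\setminus B_\sigma$ and $(V,f-c_\sigma)$ is critical. We prove:

\begin{itemize}
\item[($**$)] If $(V,f)$ has type $\sigma$, then there are arbitrarily small non-empty open sets $V_0,V_1$ with disjoint closures in $V$, and an extension $G:\overline V\setminus(V_0\cup V_1)\to B^*_\sigma$ of $f$, such that $G$ is countable over $K$ and $(V_j,G)$ has type $\sigma j$ for $j=0,1$.
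\end{itemize}

Using criticality twice, choose two solutions of $(V,f-c_\sigma)$ whose zero sets are countable, disjoint, and miss $E_0$, each with exactly one singular zero. Apply Lemma 4 to them, with $c_\sigma$ as the origin and with the two values $c_{\sigma0}$ and $c_{\sigma1}$. We get an extension $H$ of $f$. After a radial retraction we may assume it has values in $B^*_\sigma$.

The maps $H-c_{\sigma0}$ and $H-c_{\sigma1}$ have countable zero sets missing $E_0$. Since singularity depends only on germs, together they have exactly two singular zeros. Neither problem $(V,f-c_{\sigma j})$ is tame, because $f-c_{\sigma j}$ is homotopic to $f-c_\sigma$. By Lemma 2(i), each $H-c_{\sigma j}$ has a singular zero. So each has exactly one, say $x_j$.

By ($*$), there is an arbitrarily small open $V_j\ni x_j$ such that $(V_j,H-c_{\sigma j})$ is critical. Choose an open $W_j\supseteq H^{-1}(c_{\sigma j})\setminus V_j$. We may arrange that $V_0,V_1,W_0,W_1$ have disjoint closures in $V$, and that $H(\overline{V_j}\cup\overline{W_j})\subseteq B_{\sigma j}$. By Lemma 2(i), $(W_j,H-c_{\sigma j})$ is tame.

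By compactness there is an open ball $B'_j\subseteq B_{\sigma j}$ about $c_{\sigma j}$ with $H^{-1}(B'_j)\subseteq V_j\cup W_j$. Let $\theta$ be a homeomorphism of $\R^n$ which is the identity outside $B^*_{\sigma0}\cup B^*_{\sigma1}$, is radial in each $B^*_{\sigma j}$, and stretches $B'_j$ onto $B_{\sigma j}$. On $\partial V_j\cup\partial W_j$, the map $\theta H$ has values in $B^*_{\sigma j}\setminus B_{\sigma j}$ and is homotopic to $H$ in $\R^n\setminus\{c_{\sigma j}\}$. Outside the four open sets, $\theta H$ omits $K$. By Lemma 1(ii), we can redefine $\theta H$ on $W_j$ so that there it has values in $B^*_{\sigma j}$ and is countable over $K\cap B^*_{\sigma j}$. The resulting map $G$ proves ($**$).

\underline{Step 3:} \textit{The limit.} Let $(V,f)$ be critical. Replacing $f$ by $f/|f|$, we may assume it has type $\varnothing$. Apply ($**$) recursively, starting with $V_\varnothing=V$. We obtain open sets $V_\sigma$ whose diameters tend to $0$ as $|\sigma|\to\infty$, and maps
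$$G_\sigma:\overline{V_\sigma}\setminus(V_{\sigma0}\cup V_{\sigma1})\to B^*_\sigma$$
which are countable over $K$ and agree on the common boundaries. Their union $G$ is continuous on $\overline V\setminus P$, where $P$ is the Cantor set $\bigcap_k\bigcup_{|\sigma|=k}\overline{V_\sigma}$.

For $\alpha\in2^\omega$, let $G$ send the point of $\bigcap_k V_{\alpha|k}$ to the point of $\bigcap_k B^*_{\alpha|k}$. Since $G(V_\sigma)\subseteq B^*_\sigma$, the extended function is continuous on $\overline V$. Its fiber over a point of $K$ consists of one point of $P$ and a countable set for each $\sigma$. Hence $(V,f)$ is tame, a contradiction.
\end{proof}

\begin{ucl}If $\dim X\leq n$ and every problem is tame, then \textnormal{(c)} holds.\end{ucl}

\begin{proof}[Proof of Claim 4]
Take $g$ from Lemma 5(i). We may assume $g(X)\subseteq[0,1]^n$. In each rational ball contained in $(0,1)^n$, choose a Cantor set over which $g$ is countable, and a non-atomic probability measure on that set. Enumerate these measures as $\mu_1,\mu_2,\dots$. By (T5), a homeomorphism $\theta$ of the cube carries $\sum_k2^{-k}\mu_k$ to Lebesgue measure. Then $\theta g$ is as in (c).
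\end{proof}

The last step recovers $X$ from the sheets of a light map, in the spirit of Pasynkov's partial products \cite{pas}.

\begin{ucl}\textnormal{(c)} implies \textnormal{(b)}.\end{ucl}

\begin{proof}[Proof of Claim 5]
Let $g$ be as in (c). Apply (T6) over a Borel set of full measure on which the fibers are countable, and then Lusin's continuity theorem to the resulting Borel inverses. We obtain a null set $N\subseteq\R^n$ and compact sets $\Gamma_1,\Gamma_2,\ldots\subseteq X$ such that $g$ is injective on each $\Gamma_j$ and
$$X=g^{-1}(N)\cup\textstyle\bigcup_j\Gamma_j.$$

Enumerate the sheets of $g$ as $(B_k,C_k)$, $k\geq1$. Define $h_k:X\to[0,1]$ by $h_k(x)=\dist(g(x),\R^n\setminus B_k)$ for $x\in C_k$, and $h_k(x)=0$ otherwise. These functions are continuous, and they separate the points of each fiber of $g$. We have
\begin{equation}\label{lip}
|h_k(x)-h_k(x')|\leq|g(x)-g(x')|
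\end{equation}
unless one of the points lies in $C_k$ and the other in $C'_k=g^{-1}(\overline{B_k})\setminus C_k$. The compact sets $g(\Gamma_j\cap C_k)$ and $g(\Gamma_j\cap C'_k)$ are disjoint. So there are constants $\lambda_{jk}$ with
$$|h_k(x)-h_k(x')|\leq\lambda_{jk}|g(x)-g(x')|\quad\text{for }x,x'\in\Gamma_j.$$

Choose balls $A_i\subseteq\R^n$, of diameters $d_i>0$, such that $\sum_i d_i^n<\infty$ and each point of $N$ lies in infinitely many $A_i$. Then choose $\varepsilon_k>0$ so small that $\varepsilon_1\leq\frac12$, $\varepsilon_{k+1}\leq\frac12\varepsilon_k$,
$$\varepsilon_k\lambda_{jk}\leq2^{-k}\text{ for }j\leq k,\qquad\text{and}\qquad\sum_{\{i\,:\,d_i\leq\varepsilon_k\}}d_i^n\leq4^{-k}.$$
Let $\Omega$ be the compact product space of all sequences $v=(v_k)$ in $\R^{n+1}$ with $|v_k|\leq\varepsilon_k$. For $v\in\Omega$ define
$$\Phi_v=\Big(g,\sum_k h_kv_k\Big):X\to\R^{2n+1}.$$

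We first show that each $\Phi_v(X)$ is countably $n$-rectifiable. Since $\sum_k\varepsilon_k\lambda_{jk}<\infty$, the set $\Phi_v(\Gamma_j)$ is a Lipschitz image of $g(\Gamma_j)$. Now suppose $\varepsilon_{m+1}<d_i\leq\varepsilon_m$. Divide $g^{-1}(A_i)$ into $2^m$ pieces according to membership in $C_1,\dots,C_m$. By \eqref{lip}, the image of each piece has diameter at most
$$d_i+\sum_{k\leq m}\varepsilon_kd_i+\sum_{k>m}\varepsilon_k\leq4d_i.$$
For every $M$, the balls with $d_i\leq\varepsilon_M$ cover $N$. So $\Phi_v(g^{-1}(N))$ has a cover in which the $n$-th powers of the diameters sum to at most $4^n\sum_{m\geq M}2^m4^{-m}$. Hence this set is $\HH^n$-null.

It remains to find $v$ for which $\Phi_v$ is injective. For $\delta>0$, let $T_\delta$ be the compact set of pairs $(x,x')$ at distance at least $\delta$ with $g(x)=g(x')$. The set $\Omega_\delta$ of all $v$ such that $\Phi_v$ separates every pair in $T_\delta$ is open. By the Baire Category Theorem, it suffices to show that $\Omega_\delta$ is dense.

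For all large $m$, the compact set
$$\Lambda=\big\{(h_k(x)-h_k(x'))_{k\leq m}:(x,x')\in T_\delta\big\}\subseteq\R^m$$
misses $0$. The $k$-th coordinate of such a vector is $0$ or $\pm\dist(g(x),\R^n\setminus B_k)$. So $\Lambda$ lies in $3^m$ Lipschitz images of $g(X)$, and is covered by $O(r^{-n})$ balls of radius $r$ centered in $\Lambda$.

Call $(v_1,\dots,v_m)$, with $|v_k|\leq\varepsilon_k$, \textit{bad} if $\sum z_kv_k=0$ for some $z\in\Lambda$. Then $|\sum z'_kv_k|\leq r$ for one of the centers $z'$. Since $\Lambda$ is bounded away from $0$, each such inequality holds on a set of measure $O(r^{n+1})$, uniformly in $z'$. Letting $r\to0$, we see that the bad tuples form a null set. Every other tuple, followed by zeros, belongs to $\Omega_\delta$. As $m$ is arbitrarily large, $\Omega_\delta$ is dense.
\end{proof}

We have shown (a)$\Rightarrow$(d)$\Rightarrow$(c) for $n\neq2$, and (a)$\Rightarrow$(e)$\Rightarrow$(c) for $n\geq2$. Together with (c)$\Rightarrow$(b)$\Rightarrow$(a), this proves Theorem 1.

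\section{Closed sums and biconnected sets}

For $n=1$, the next result extends Mauldin's theorem from finite to countable unions. It also contains the compact case of the Stasyuk--Tymchatyn theorem quoted in the Introduction.

\begin{ut}Let $n\neq2$. If a compactum $X$ is a countable union of closed sets $X_k$, each admitting a metric of $\sigma$-finite $\HH^n$, then $X$ admits such a metric.\end{ut}

\begin{proof}
Given a countable $E$, choose $Q_k\subseteq X_k\setminus E$ as in (d), and put $Q=\bigcup_kQ_k$. By the countable closed sum theorem, $\dim(X\setminus Q)<n$. Apply Theorem 1.
\end{proof}

We now return to the question of Grispolakis. The counting argument below is modeled on Whyburn's treatment of local separating points; compare \cite{why}.

\begin{ut}No biconnected set and no indecomposable connected set embeds into a totally rational compactum. In particular, no compactification of either connected set constructed in \cite{lip} has $\sigma$-finite length in any compatible metric.\end{ut}

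\begin{proof}
Let $Y$ be a non-degenerate connected subset of a totally rational compactum $X$. Take $g:X\to\R$ as in (c). Since $g$ is light, $g(Y)$ is a non-degenerate interval. For almost every $t\in g(Y)$, the non-empty set $Y\cap g^{-1}(t)$ lies in a countable compactum, and so has an isolated point $y_t$. There are only countably many sheets. Hence there is one sheet $(B,C)$ and an uncountable $T\subseteq B$ such that $Y\cap C\cap g^{-1}(t)=\{y_t\}$ for all $t\in T$.

Choose $s<t<u<s'<t'<u'$ in $T$. The set $Y\cap C\cap g^{-1}[s,u]$ is a proper closed subset of $Y$ and a neighborhood of $y_t$. Its boundary in $Y$ lies in $\{y_s,y_u\}$. Since $Y$ is connected, each of its non-empty clopen subsets contains $y_s$ or $y_u$. So it has at most two components, and one of them is a closed connected neighborhood $M$ of $y_t$ in $Y$. In the same way, $y_{t'}$ has a closed connected neighborhood $M'$ disjoint from $M$.

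Thus $Y$ is not indecomposable. Let $M''$ be the component of $Y\setminus M$ containing $M'$. By a theorem of Knaster and Kuratowski \cite{kk} (see \cite[\S46]{kur}), removing from a connected space one component of the complement of a connected set leaves a connected set. So $M''$ and $Y\setminus M''$ are both connected and non-degenerate, and $Y$ is not biconnected.
\end{proof}

\section{The exceptional dimension}

\begin{ue}There is a continuum $X$ which satisfies (d), but not (a), for $n=2$.

We will attach many small tori to a disc. They do not obstruct maps into the once-punctured plane, whose fundamental group is abelian. They do obstruct maps into the twice-punctured plane.

A \textit{bow-tie} is a union $D=D^0\cup D^1$ of two polygonal discs which meet in one common boundary point. Its \textit{rim} is the figure eight $\partial D^0\cup\partial D^1$. It \textit{splits} a pair $(x_0,x_1)$ if $x_i$ is interior to $D^i$ for $i=0,1$. Here the interior and boundary of a disc are meant in the manifold sense.

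Let $\Delta$ be a polygonal disc in the plane. For each $j$, the pairs in $\Delta$ with
$$2^{-j-1}\leq|x_0-x_1|\leq2^{-j}\quad\text{and}\quad\dist(x_0,\partial\Delta)\geq2^{2-j}$$
form a compact set. So finitely many bow-ties in $\Delta$, of diameter at most $2^{1-j}$, suffice to split all of them. The union of these finite families over all $j$ beyond some $j_0$ is a null-sequence, which we call a \textit{splitting family} for $\Delta$.

We define compact polyhedra $X_0\subseteq X_1\subseteq\cdots$ and retractions $r_k:X_{k+1}\to X_k$. Let $X_0\subseteq\R^2$ be a triangle. Given $X_k$, fix a triangulation and a metric $\rho_k\leq1$ on it. The \textit{basic discs} of $X_k$ are its triangles and the unions of two triangles with a common edge. Identify each of them piecewise linearly with a plane polygon, and choose a splitting family for it. Take $j_0$ so large that, for each $i\leq k$, the image in $X_i$ of each of these bow-ties has $\rho_i$-diameter less than $2^{-k}$.

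Select one bow-tie $D_k$ from all those chosen so far, in such a way that every chosen bow-tie is eventually selected exactly once. Form $X_{k+1}=X_k\cup T_k$, where $T_k$ is a torus whose meridian and longitude are identified piecewise linearly with the two circles in the rim of $D_k$. Since $D_k$ is contractible, there is a retraction $r_k$ with $r_k(T_k)\subseteq D_k$.

Let $X$ be the inverse limit, with projections $p_k$ and metric $\sum_k2^{-k-1}\rho_k(p_kx,p_kx')$. It is a continuum of dimension at most $2$. Regard $X_k$ as a subset of $X$. Then $p_k$ is a retraction which moves points by less than $2^{-k}$. The bow-ties chosen at stage $k$ form a null-sequence of sets of diameter less than $2^{1-k}$. It follows that $(T_k\cup D_k)_k$ is a null-sequence. Consequently:

\begin{itemize}
\item[($\dagger$)] Let $x$ be interior to a basic disc $\Delta$, and let $O$ be a neighborhood of $x$ in $X$. Every pair of distinct points of $\Delta$ sufficiently near $x$ is split by some $D_k\subseteq\Delta$ with $T_k\cup D_k\subseteq O$.
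\end{itemize}

\begin{ucl}$X$ satisfies \textnormal{(d)} with $n=2$.\end{ucl}

\begin{proof}[Proof of Claim 6]
Let $E$ be countable. Each $X_k$ is a union of triangles, so it meets each rim in a nowhere dense set. Hence there is a countable $Q$ which misses $E$ and all the rims, such that $Q\cap X_k$ is dense in $X_k$ for every $k$. We show that every problem $(V,f)$ has a solution with zero set in $Q$.

Extend $f$ to $h:X\to\R^2$. Choose $\delta,\gamma>0$ so that $|h|>2\delta$ on the closed $2\gamma$-neighborhood of $\partial V$. Take $k$ so large that $|hp_k-h|<\delta$ and, for all $m\geq k$, the map $p_m$ moves points by less than $\gamma$ and $T_m\cup D_m$ has diameter less than $\gamma$.

There is $h_k:X_k\to\R^2$ within $\delta$ of $h$ whose zero set $S$ is a finite subset of $Q$. To obtain it, take a piecewise linear approximation in general position on a fine subdivision, and move each zero into $Q$ by a homeomorphism of its triangle which fixes the boundary. Note that every point of $S$ is more than $2\gamma$ from $\partial V$.

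For $m\geq k$, extend $h_m$ to $h_{m+1}:X_{m+1}\to\R^2$ without new zeros, as follows. If $D_m\cap S=\varnothing$, let $h_{m+1}=h_mr_m$. Otherwise, extend $h_m$ from the rim of $D_m$ to any map $T_m\to\R^2\setminus\{0\}$. This is possible because the rim misses $S$, the $2$-cell of $T_m$ is attached along a commutator, and $\pi_1(\R^2\setminus\{0\})$ is abelian.

The tori of the second kind accumulate only at $S$. So near each point of $X\setminus S$ the sequence $(h_mp_m)$ is eventually constant, and its limit is a map $u:X\setminus S\to\R^2\setminus\{0\}$. By the choice of $k$, the set $p_{m+1}(\partial V)$ misses $T_m$ whenever $T_m$ is of the second kind. Hence on $\partial V$ we have $u=h_kp_k$, which is linearly homotopic to $f$ in $\R^2\setminus\{0\}$. Now apply Lemma 1(i) to $\dist(\cdot,S)\,u/|u|$, extended by zero on $S$ (or to $u$, if $S=\varnothing$). This gives the required solution.

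By Lemma 5(ii), there is a light map $g:X\to\R^2$ and a dense set $Y\subseteq\R^2$ with $g^{-1}(Y)\subseteq Q$. The restriction $X\setminus g^{-1}(Y)\to\R^2\setminus Y$ is closed, and $\dim(\R^2\setminus Y)\leq1$. By (T1), $\dim(X\setminus Q)\leq1$.
\end{proof}

\begin{ucl}$X$ has no compatible metric of $\sigma$-finite $\HH^2$.\end{ucl}

\begin{proof}[Proof of Claim 7]
Suppose it has one. Approximate $p_0$ by a Lipschitz map $g:X\to\R^2$, so closely that $g|\partial X_0$ winds once about every point of some ball $B$. Let $Y$ be the set of $y\in B$ such that $g^{-1}(y)$ is countable and contains no vertex of any $X_k$. By (T4), $Y$ is uncountable.

Call $x\in g^{-1}(Y)$ \textit{essential in} a basic disc $\Delta$ if $x$ is interior to $\Delta$, and every neighborhood of $x$ contains a disc $A\subseteq\Delta$ such that $g|\partial A$ omits $g(x)$ and has non-zero winding number about it. Call $x$ \textit{essential} if it is essential in some basic disc of some $X_k$. The other points can be removed:

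\begin{itemize}
\item[($\ddagger$)] Let $F\subseteq X_m$ be compact and $Y'\subseteq Y$ finite. Suppose $R=F\cap g^{-1}(Y')$ has no essential point. Then $g|F$ can be changed inside any neighborhood of $R$ so that it omits $Y'$.
\end{itemize}

To see this, realize $X_m$ linearly in a Euclidean space. A small ball of $X_m$ about $x\in R$ is a disc, or a union of half-discs with a common diameter. Its boundary sphere is a graph in which every simple closed curve bounds a small disc in a basic disc having $x$ in its interior. For all but countably many radii the sphere misses $g^{-1}(Y')$. Since $x$ is not essential, for small such radii $g$ is null-homotopic on the sphere, as a map into a small punctured disc about $g(x)$. So $g$ can be redefined inside the ball to omit $Y'$.

The countable compactum $R$ is covered by finitely many such open balls with disjoint closures. Indeed, first choose balls about the finitely many points of highest Cantor--Bendixson rank. The rest of $R$ is a compactum of lower rank which misses the closed balls, so induction applies. This proves ($\ddagger$).

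Applying ($\ddagger$) to $F=X_0$, we see that $g^{-1}(y)$ has an essential point for each $y\in Y$. The fiber is a countable compactum, so one of its essential points, $x_y$, is isolated from the others. By countability there are a basic disc $\Delta$ and an open $O\subseteq X$ such that, for uncountably many $y$, the point $x_y$ is essential in $\Delta$ and is the only essential point of $g^{-1}(y)\cap O$. One of these points is a limit of the others. By ($\dagger$), two of them, $x_0$ and $x_1$, are split by a bow-tie $D_k=D^0\cup D^1\subseteq\Delta$ with $T_k\cup D_k\subseteq O$. Put $y_i=g(x_i)$.

Choose a small disc $A_i$ near $x_i$, in the interior of $D^i$, such that $y_{1-i}\notin g(A_i)$ and $g|\partial A_i$ has winding number $w_i\neq0$ about $y_i$. By ($\ddagger$), $A_i$ contains an essential point of $g^{-1}(y_i)$. So $x_i$ is interior to $A_i$.

Let $F$ be $T_k\cup D_k$ with the interiors of $A_0$ and $A_1$ removed. By ($\ddagger$), there is a map $g':F\to\R^2\setminus\{y_0,y_1\}$ which equals $g$ on $\partial A_0\cup\partial A_1$. The curves $\partial D^i$ and $\partial A_i$ cobound an annulus in $F$. So the loops $g'|\partial D^0$ and $g'|\partial D^1$ have homology classes $(w_0,0)$ and $(0,w_1)$, which are linearly independent. But these loops commute in the free group $\pi_1(\R^2\setminus\{y_0,y_1\})$, because $g'$ is defined on $T_k$. Commuting elements of a free group are powers of one element. This is a contradiction.
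\end{proof}

Claims 6 and 7 establish Example 1.
\end{ue}

\section{Conclusion}

The Eilenberg--Harrold characterization of finite length remains true when finite length is replaced by $\sigma$-finite length and finite boundaries by countable ones. The requirement that the boundaries avoid a prescribed countable set is also enough to exclude the connected sets of \cite{lip}.

The target $\R^3$ in the case $n=1$ of Theorem 1 cannot be reduced, since there are non-planar graphs. Our embeddings give no information about curves which already lie in the plane.

\begin{uq}Is every totally rational plane continuum homeomorphic to a plane set of $\sigma$-finite length?\end{uq}

\end{document}
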